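\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Xan}{X^{\operatorname{an}}_v}
\newcommand{\muinv}{\mu_{\varphi,v}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Pic}{\operatorname{Pic}}
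\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}

\title[Dynamical Good Reduction]{Good reduction of polarized dynamical systems over the function field of a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\varphi$ be a polarized endomorphism of a smooth projective variety $X$ over the function field of a curve in characteristic zero. We prove that $\varphi$ has potential good reduction at a place $v$ if and only if its invariant measure on the Berkovich space $\Xan$ charges a divisorial point. This establishes a corrected form of a conjecture of Faber, for every smooth $X$. We deduce that potential good reduction is a birational invariant and passes to rational factors, and we prove a Bogomolov-type theorem for correspondences between a system with good reduction and one with bad reduction.
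\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A criterion for good reduction produces a smooth model from information on the generic fiber. For an abelian variety, that information is the Galois action on torsion points \cite{ST}. For a rational map of the projective line, it is the measure to which small points equidistribute. The purpose of this article is to prove a criterion of the second kind for polarized endomorphisms of arbitrary smooth projective varieties.

Let $\BB$ be a smooth proper geometrically connected curve over a field $k$, let $K=k(\BB)$, and let $v$ be a place of $K$. A \emph{dynamical system} $(X,\varphi,L)$ over $K$ is given by a projective variety $X$, a morphism $\varphi:X\to X$, and an ample line bundle $L$ with $\varphi^*L\cong L^q$ for some $q\geq 2$. Faber \cite[Thm.~4.1]{Fab} showed that generic nets of subvarieties whose dynamical height $h_\varphi$ tends to zero equidistribute on $\Xan$ toward the invariant probability measure $\muinv$.

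Suppose $X$ is smooth. Following \cite{Fab}, the system has \emph{good reduction} at $v$ if $X$ has a smooth projective model over $\OO_{\BB,v}$ to which $\varphi$, $L$ and an isomorphism $\varphi^*L\cong L^q$ extend. It has \emph{potential good reduction} if this holds at a place above $v$ of a finite extension of $K$, and \emph{genuinely bad reduction} otherwise. Faber conjectured that potential good reduction is exactly the case in which $\muinv$ is supported at one point \cite[Conj.~5.4]{Fab}.

The conjecture needs a correction, because in dimension two the measure of a system with bad reduction can be concentrated at a point that is not visible on any model (Example~\ref{ex:zero}). Call a point of $\Xan$ \emph{divisorial} if it is the valuation attached to a component of the special fiber of a normal model. Call a point $\xi$ \emph{totally invariant} if $\varphi^{-1}(\xi)=\{\xi\}$.

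\begin{thm}\label{thm:main}
Suppose $k$ has characteristic zero, and let $(X,\varphi,L)$ be a dynamical system over $K$ with $X$ smooth and geometrically connected. The following are equivalent.
\begin{enumerate}
\item[(i)] The system has potential good reduction at $v$.
\item[(ii)] At a place above $v$ of a finite extension of $K$, the map $\varphi$ extends to an endomorphism of some projective model of $X$, with arbitrary singularities.
\item[(iii)] The measure $\muinv$ is the Dirac mass at a divisorial point.
\item[(iv)] The measure $\muinv$ gives positive mass to some divisorial point.
\item[(v)] Some iterate of $\varphi$ has a totally invariant divisorial point.
\end{enumerate}
\end{thm}

Condition (v) involves only the function field of $X$. It says that on one component of the special fiber of one model, an iterate of $\varphi$ reduces to a \emph{rational} self-map without losing topological degree. The theorem turns this into a morphism of a smooth model. It is deduced from Theorem~\ref{thm:model}, which also constructs a model when $X$ has klt singularities. Together with Faber's equidistribution theorem it gives the following result of Bogomolov type.

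\begin{thm}\label{thm:bogomolov}
Suppose $k$ has characteristic zero. Let $(X,\varphi,L)$ and $(X',\varphi',L')$ be dynamical systems on smooth geometrically connected varieties over $K$. Assume that at some place the first has potential good reduction and the second has genuinely bad reduction. Let $Y\subset X\times X'$ be a subvariety that dominates $X'$ and is generically finite over its image in $X$. Then for some $\varepsilon>0$ the set
\[
\{(x,x')\in Y(\overline K): h_\varphi(x)+h_{\varphi'}(x')<\varepsilon\}
\]
is not Zariski dense in $Y$.
\end{thm}

For $X=\PP^1$, Theorem~\ref{thm:main} is contained in work of Baker \cite{Bak}, Baker/Rumely \cite{BR} and Favre/Rivera-Letelier \cite{FRL}. There every divisorial point becomes the Gauss point after a field extension and a change of coordinate, so the model is given in advance. For abelian varieties the theorem follows from semistable reduction and Gubler's description of canonical measures \cite{Gub}. Neither method applies to a general $X$. Favre/Truong/Xie \cite{FTX} take the existence of a model as in (ii) as their definition of good reduction, and prove that it implies zero entropy; by our theorem the two notions agree for smooth $X$ after finite extension. Cantat/Xie \cite{CX} study birational conjugacies between endomorphisms of $\PP^2$. Theorem~\ref{thm:bogomolov} lies in the direction of the geometric dynamical Bogomolov conjecture of Gauthier/Vigny \cite{GV}, which we do not prove in general. Nor do we treat positive characteristic, where Theorem~\ref{thm:main} is false (Example~\ref{ex:p}).

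The proof has two parts. The first shows that the ring of sections of powers of $L$ that are integral at the totally invariant point $\xi$ is finitely generated. We average the push-forwards of a boundary divisor until its weight function is nearly minimal at $\xi$. The ring then becomes a log canonical ring, and \cite{BCHM} applies. Weight functions are due to Kontsevich/Soibelman and Musta\c{t}\u{a}/Nicaise \cite{MN}, and their link with the minimal model program is due to Nicaise/Xu \cite{NX}. Boundaries built from ramification divisors appear in work on the Calabi--Yau property of varieties with an endomorphism \cite{BG,Yos}.

The second part shows that the resulting model is smooth. Its non-smooth locus is cut out by an ideal that is preserved by every linear map $\varphi^m_*\OO\to\OO$, and we show that this forces the ideal to be trivial. The argument imitates the theory of Frobenius-compatible ideals \cite{Sch}. Trace maps of endomorphisms are used in a similar spirit by Kawakami/Totaro \cite{KT}, and Jiang/Luo \cite[Prop.~2.14]{JL} prove a related smoothness theorem for Albanese maps. Our treatment of totally invariant singular points is close to that of Broustet/H\"oring \cite{BH}.

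Section~\ref{sec:points} proves the equivalence of (iii), (iv) and (v), along with the estimates needed later. Section~\ref{sec:weights} constructs the boundary. We state and prove the main theorem in section~\ref{sec:proof}, and we give applications in section~\ref{sec:cor}. The two examples are in section~\ref{sec:appendix}.

\section{Divisorial Points and the Invariant Measure}\label{sec:points}

\subsection{Notation and Terminology}

Until the appendix, $k$ has characteristic zero. Write $O=\OO_{\BB,v}$ and fix a uniformizer $t$. We assume that $X$ is normal and geometrically integral of dimension $d\geq1$, with function field $F$. The map $\varphi$ is finite of degree $q^d$. A \emph{model} is a flat projective $O$-scheme with generic fiber $X$. Replacing $L$ by a power does not change $\muinv$, so we take $L$ very ample. For singularities of pairs we follow \cite{KM}.

Fix an isomorphism $\varphi^*L\cong L^q$ and the corresponding invariant metric at $v$ \cite[\S3.1]{Fab}. For a rational section $s$ of $L^N$ and a point $x\in\Xan$ at which it is defined, put $x(s)=-\log\|s(x)\|$. Thus $x(t)=1$, and invariance means $x(\varphi^*s)=\varphi(x)(s)$.

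Let $\DD\subset\Xan$ be the set of divisorial points. These are the valuations $\ord_G/\ord_G(t)$, where $G$ is a component of the special fiber of a normal model. Equivalently, they are the valuations of $F$ extending $\ord_v$ whose residue field has transcendence degree $d$ over $k$. The preimages of $x\in\DD$ are the extensions of $x$ along $\varphi^*:F\to F$, and they lie in $\DD$. Let $m(y)$ be the product of the ramification index and the residue degree of $\varphi$ at $y$, so that $\sum_{\varphi(y)=x}m(y)=q^d$. At a fixed point the ramification index is $1$. Hence $\xi\in\DD$ is totally invariant if and only if it is fixed with residue degree $q^d$.

For a function $h$ on $\DD$, define
\[
\Lambda h(x)=q^{-d}\sum_{\varphi(y)=x}m(y)h(y).
\]
This operator preserves inequalities and fixes constants, and $\Lambda^n$ is the operator attached to $\varphi^n$. A nonzero rational section $s$ of $L^{qN}=\varphi^*L^N$ has a norm $\Nm(s)$, which is a rational section of $L^{q^dN}$ with divisor $\varphi_*\Div(s)$. The formula for the valuation of a norm reads
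\begin{equation}\label{eq:norm}
x(\Nm(s))=\sum_{\varphi(y)=x}m(y)\,y(s)\qquad(x\in\DD).
\end{equation}

Let $\VV$ be the real vector space of functions on $\DD$ spanned by the functions
\begin{equation}\label{eq:psi}
\psi(x)=\min_i x(s_i),
\end{equation}
where $s_1,\dots,s_n$ are nonzero global sections of a single $L^N$, $N\geq0$. It contains the constants. Since $k$ is infinite, a general $k$-linear combination $s$ of the $s_i$ satisfies $x(s)=\psi(x)$ at any finitely many prescribed points $x$.

When the $s_i$ have no common zero, \eqref{eq:psi} defines a continuous function on $\Xan$. Let $\VV_0$ be the span of these continuous functions. Let $\ZZ_0$ be the normalized closure of $X$ in $\PP^M_O$ for the embedding given by a basis $z_0,\dots,z_M$ of $H^0(X,L)$, and put $g(x)=\min_i x(z_i)$. The model functions are spanned by the functions $x\mapsto x(\fb)$, where $\fb$ is an ideal sheaf on $\ZZ_0$ containing a power of $t$. As $\fb\otimes\OO(N)$ is globally generated for large $N$, these have the form $\psi-Ng$. So $\VV_0$ contains the model functions, and it is dense among continuous functions \cite[\S2.3]{Fab}.

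\subsection{Preliminary Lemmas}

\begin{lem}\label{lem:measure}
There is a probability measure $\mu_0$ supported on a finite subset of $\DD$ such that
\begin{equation}\label{eq:limit}
\int h\,d\muinv=\lim_{n\to\infty}\int\Lambda^nh\,d\mu_0
\end{equation}
for every continuous $h$ on $\Xan$. Every preimage of a divisorial atom of $\muinv$ is an atom.
\end{lem}

\begin{proof}
Let $\ZZ_n\to\ZZ_0$ be the normalization of $\ZZ_0$ in $(\varphi^n)^*:F\to F$. Then $\ZZ_n$ is a model of $X$, and the pullbacks of $\OO(1)$ induce metrics on $L$ that converge uniformly to the invariant metric. The associated probability measures $\mu_n$ therefore converge to $\muinv$. By \cite[\S2.4]{Fab}, $\mu_n$ gives each component $G$ of the special fiber of $\ZZ_n$ a mass proportional to $\ord_G(t)\deg(G)$. The projection formula gives $\int h\,d\mu_n=\int\Lambda^nh\,d\mu_0$, which proves \eqref{eq:limit}.

Next we check that $\Lambda h$ is the restriction of an element of $\VV_0$ whenever $h\in\VV_0$. Take $\psi$ as in \eqref{eq:psi}, with no common zero; after raising the $s_i$ to the $q$th power we may assume $q\mid N$. Expand $\Nm(\sum T_is_i)=\sum_\alpha c_\alpha T^\alpha$. Taking $T\in k^n$ general shows that the sections $c_\alpha$ have no common zero and, by \eqref{eq:norm}, that $q^d\Lambda\psi(x)=\min_\alpha x(c_\alpha)$.

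By \eqref{eq:limit} we now have $\int\Lambda h\,d\muinv=\int h\,d\muinv$ for $h\in\VV_0$. If $h\geq0$, then $\Lambda h\geq0$ on the closure of $\DD$, which contains the support of $\muinv$. So for $y\in\DD$ and $x=\varphi(y)$,
\[
\int h\,d\muinv\geq\muinv(\{x\})\,\Lambda h(x)\geq q^{-d}\muinv(\{x\})\,h(y).
\]
Take the infimum over nonnegative $h\in\VV_0$ with $h(y)\geq1$. We get $\muinv(\{y\})\geq q^{-d}\muinv(\{x\})$.
\end{proof}

By a \emph{resolution} we mean a regular projective $O$-scheme $\YY$ with a birational morphism to $\ZZ_0$, whose special fiber $\YY_v=\sum b_iE_i$ has simple normal crossing support. Its generic fiber may be a nontrivial modification of $X$. For $x=\ord_G/\ord_G(t)\in\DD$, write
\[
A(x)=\frac{A_\YY(G)}{\ord_G(t)}>0,
\]
where $A_\YY(G)$ is the log discrepancy of $G$ over $\YY$. For a $\QQ$-divisor $D$ on $\YY$, the number $x(D)$ is computed from a local equation at the center of $x$. A rational section $s$ of $L^N$ is also a rational section of the pullback of $\OO(N)$ to $\YY$, and
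\begin{equation}\label{eq:modelmetric}
x(s)=x(\Div_\YY(s))+Ng(x).
\end{equation}
The function $x\mapsto x(D)$ lies in $\VV$ for every $D$. Indeed, it suffices to treat the case where $\OO(D)$ is generated by rational functions $u_j$. Then $x(D)=-\min_j x(u_j)$, and the $u_j$ are ratios of sections of some $L^N$ with a common denominator.

The next estimate follows an argument of Boucksom/Favre/Jonsson \cite{BFJ}.

\begin{lem}\label{lem:izumi}
Fix a resolution $\YY$ and a point $\xi\in\DD$. There is a constant $C$ such that for all $N\geq1$, all nonzero $s\in H^0(X,L^N)$ and all $x\in\DD$,
\[
-CN\leq x(s)-\xi(s)\leq CN(1+A(x)).
\]
\end{lem}

\begin{proof}
We let $C$ denote various constants independent of $N$, $s$ and $x$. Write $\Div_\YY(s)=H+V+\lambda\YY_v$, where $H$ is effective and horizontal, $\lambda\in\QQ$, and $V=\sum a_iE_i$ has $\min a_i=0$. Let $\mathcal A$ be very ample on $\YY$. For each $i$,
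\[
(H+V)\cdot E_i\cdot\mathcal A^{d-1}\leq CN\qquad\text{and}\qquad H\cdot E_i\cdot\mathcal A^{d-1}\geq0.
\]
Hence $a_j\leq C(N+a_i)$ whenever $E_j$ meets $E_i$. The special fiber is connected, so $a_j\leq CN$ for all $j$. It follows that $H|_{E_i}$ has degree at most $CN$, and so $H+V$ has multiplicity at most $CN$ at every point of $\YY_v$. The standard bound for the log canonical threshold in terms of the multiplicity \cite[Prop.~9.5.13]{Laz} gives
\[
0\leq x(H+V)\leq CN\,A(x).
\]
Apply this to $x$ and to $\xi$, and use \eqref{eq:modelmetric} and the boundedness of $g$.
\end{proof}

\subsection{Totally Invariant Points}

\begin{prop}\label{prop:invariant}
Let $\xi\in\DD$ be totally invariant, and fix a resolution $\YY$.
\begin{enumerate}
\item[(a)] For a nonzero $s\in H^0(X,L^N)$ there are $a_i\in H^0(X,L^{iN})$ with $\xi(a_i)\geq iq\,\xi(s)$ and
\[
(s^q)^{q^d}+\sum_{i=1}^{q^d}\varphi^*(a_i)\,(s^q)^{q^d-i}=0.
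\]
\item[(b)] For every such $s$ and every $x\in\DD$, we have $x(s)\geq\xi(s)$.
\item[(c)] For each $h\in\VV$ there is a constant $C$ such that, for all $x\in\DD$ and $n\geq0$,
\[
|\Lambda^nh(x)-h(\xi)|\leq Cq^{-n}(1+A(x)).
\]
\item[(d)] We have $\muinv=\delta_\xi$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) View $s^q$ as a section of $\varphi^*L^N$ and take its characteristic polynomial for the extension $F/\varphi^*F$. The coefficients are regular because $X$ is normal. Since $\xi$ has a unique extension along $\varphi^*$, all the roots have valuation $q\,\xi(s)$.

(b) Let $c$ be the supremum of $(\xi(s)-x(s))/N$ over all $N\geq1$, $s$ and $x$. Lemma~\ref{lem:izumi} shows $0\leq c<\infty$. By the equation in (a), there is an $i$ with
\[
q\,x(s)\geq\frac{\varphi(x)(a_i)}{i}\geq\frac{\xi(a_i)}{i}-cN\geq q\,\xi(s)-cN.
\]
Thus $c\leq c/q$, and $c=0$.

(c) We may take $h=\psi$ as in \eqref{eq:psi}. Given $x$ and $n$, choose a combination $s$ of the $s_i$ that computes $\psi$ at $\xi$ and at every point of $\varphi^{-n}(x)$. Let $\sigma$ be the norm of $s^{q^n}$ under $\varphi^n$. It is a global section of $L^{q^{dn}N}$. By \eqref{eq:norm} and total invariance,
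\[
\Lambda^n\psi(x)-\psi(\xi)=q^{-n}q^{-dn}\big(x(\sigma)-\xi(\sigma)\big).
\]
Now apply Lemma~\ref{lem:izumi} to $\sigma$.

(d) By (c) and \eqref{eq:limit}, $\int h\,d\muinv=h(\xi)$ for all $h$ in the dense space $\VV_0$.
\end{proof}

\begin{prop}\label{prop:equiv}
Conditions \emph{(iii)}, \emph{(iv)} and \emph{(v)} of Theorem~\ref{thm:main} are equivalent, and they follow from \emph{(ii)}. When they hold, the support of $\muinv$ is totally invariant for $\varphi$ itself. Moreover, after a finite extension of $K$ there is a totally invariant divisorial point with the same value group as the base field.
\end{prop}

\begin{proof}
Clearly (iii) implies (iv). Let $\xi$ be a divisorial atom. Since $\muinv$ is invariant, all of its atoms are periodic, by Poincar\'e recurrence. Let $n$ be the period of $\xi$. By Lemma~\ref{lem:measure}, each point of $\varphi^{-n}(\xi)$ is an atom, hence periodic, hence equal to $\xi$. This is (v).

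Assume (v), say $\varphi^{-n}(\xi)=\{\xi\}$. The maps $\varphi$ and $\varphi^n$ have the same invariant measure, so Proposition~\ref{prop:invariant}(d) gives (iii). Invariance of the measure then shows $\varphi(\xi)=\xi$, and so $\varphi^{-1}(\xi)=\{\xi\}$.

For the remaining assertions, observe that (v) holds as soon as there is a nonempty finite set $T\subset\DD$ with $\varphi^{-1}(T)\subset T$. Indeed, the sets $\varphi^{-1}(x)$ for $x\in T$ are disjoint and nonempty, so $\varphi^{-1}$ is a permutation of $T$.

Suppose (ii) holds over $K'$, and normalize the model. For reasons of dimension, any point mapping to a generic point of the special fiber is again such a generic point. The observation applies to the corresponding divisorial points, so $\varphi_{K'}$ has a totally invariant divisorial point $\xi'$. Its restriction $\xi$ to $F$ is divisorial and fixed. Residue degrees are multiplicative, so $\varphi$ has the same residue degree at $\xi$ as at $\xi'$, namely $q^d$. Thus $\xi$ is totally invariant.

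Finally, let $\xi$ be totally invariant with value group $\frac1b\mathbb Z$, and put $K'=K(t^{1/b})$. The observation applies to the set of extensions of $\xi$ to $K'(X)$. By Abhyankar's lemma they all have value group $\frac1b\mathbb Z$.
\end{proof}

\section{Boundaries and Weight Functions}\label{sec:weights}

In this section $\xi\in\DD$ is totally invariant and $X$ is of \emph{klt type}, meaning that $(X,\Gamma)$ is klt for some effective $\QQ$-divisor $\Gamma$. A \emph{boundary} will mean an effective $\QQ$-divisor $\Delta$ such that $(X,\Delta)$ is klt and $K_X+\Delta\sim_\QQ cL$ for some rational $c>0$. Boundaries exist: for large $c$, add to $\Gamma$ a general effective $\QQ$-divisor with small coefficients in the ample class $cL-K_X-\Gamma$.

\subsection{The Weight Function of a Boundary}

For a nonzero rational form $\eta\in\Omega^d_{F/K}$, we have $\eta\wedge dt\in\Omega^{d+1}_{F/k}$. For $x=\ord_G/\ord_G(t)$, put
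\[
a_\eta(x)=\frac{\ord_G(\eta\wedge dt)+1}{\ord_G(t)}.
\]
Ramification is tame and $\varphi^*t=t$, so
\begin{equation}\label{eq:tame}
a_{\varphi^*\eta}(y)=a_\eta(\varphi(y)).
\end{equation}
Given a boundary $\Delta$, choose an integer $r\geq1$ and a rational section $s$ of $L^{rc}$ with
\begin{equation}\label{eq:s}
\Div(s)=r(\Div(\eta)+\Delta).
\end{equation}
Up to an additive constant, the function $x\mapsto a_\eta(x)-x(s)/r$ is independent of $\eta$, $r$ and $s$. We choose the constant so that it vanishes at $\xi$, and call the result the \emph{weight function} $w_\Delta$. A rational convex combination of boundaries is a boundary, and its weight function is the same combination of the weight functions.

Let $R$ be the ramification divisor of $\varphi$ on $X$.

\begin{lem}\label{lem:push}
If $\Delta$ is a boundary, then so is $\Delta'=q^{-d}\varphi_*(R+\Delta)$, and $w_{\Delta'}=\Lambda w_\Delta$.
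\end{lem}

\begin{proof}
Choose $r$ with $q\mid rc$ and a rational section $s$ of $L^{rc}$ with $\Div(s)=r(\Div(\varphi^*\eta)+\Delta)$. Since $\Div(\varphi^*\eta)=\varphi^*\Div(\eta)+R$, we find
\[
\Div(\Nm(s))=rq^d(\Div(\eta)+\Delta').
\]
Hence $K_X+\Delta'\sim_\QQ(c/q)L$. By \eqref{eq:norm} and \eqref{eq:tame},
\[
a_\eta(x)-\frac{x(\Nm(s))}{rq^d}=q^{-d}\sum_{\varphi(y)=x}m(y)\left(a_{\varphi^*\eta}(y)-\frac{y(s)}{r}\right).
\]
The same identity holds for divisorial valuations of $F$ that are trivial on $K$, if we set $a_\eta(\lambda\ord_G)=\lambda(\ord_G(\eta)+1)$ and let $y(s)$ be the order of vanishing. In that case it expresses each log discrepancy of $(X,\Delta')$ as an average of log discrepancies of $(X,\Delta)$. So $(X,\Delta')$ is klt. On $\DD$ the identity gives $w_{\Delta'}=\Lambda w_\Delta$, the normalizations being compatible because $\Lambda h(\xi)=h(\xi)$.
\end{proof}

With $\eta,r,s$ as in \eqref{eq:s}, define a $\QQ$-divisor on any resolution $\YY$ by
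\[
B=\tfrac1r\Div_\YY(s)-\Div_\YY(\eta\wedge dt).
\]
Write $B=B_h+B_v$ for its horizontal and vertical parts. On the generic fiber, $K_\YY+B_h$ is the pullback of $K_X+\Delta$. Thus the coefficients of $B_h$ are less than $1$, and its negative part is exceptional over $X$. We say that $\YY$ is \emph{adapted} to $\Delta$ if $B_h+\YY_v$ has simple normal crossing support and $\xi$ is given by a component $E$ of $\YY_v$. Adapted resolutions exist by Hironaka's theorem.

\begin{lem}\label{lem:bounds}
Let $\YY$ be adapted to the boundary $\Delta$. There is a function $h\in\VV$ with $h(\xi)=0$ and $w_\Delta\geq h$, and there is a constant $C>0$ with $1+A\leq C(w_\Delta+C)$ on $\DD$.
\end{lem}

\begin{proof}
We have $a_\eta(x)=A(x)+x(\Div_\YY(\eta\wedge dt))$. With \eqref{eq:modelmetric}, this gives
\[
w_\Delta(x)=A(x)-x(B_h)+h_0(x),\qquad h_0(x)=-x(B_v)-c\,g(x)+\text{constant}.
\]
The function $h_0$ is bounded and lies in $\VV$. A divisor $D$ with simple normal crossing support and coefficients at most $1$ satisfies $x(D)\leq A(x)$. Taking $D=B_h+\sum E_i$ gives
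\[
w_\Delta(x)\geq h(x):=x\big(\textstyle\sum E_i\big)+h_0(x),
\]
with equality at $\xi$. Taking $D=B_h/(1-\delta)$ for small $\delta>0$ gives $w_\Delta\geq\delta A+h_0$, which implies the second assertion.
\end{proof}

\subsection{A Nearly Minimal Boundary}

\begin{prop}\label{prop:boundary}
There is a boundary $\Delta$ with $w_\Delta\geq-\frac12$ on $\DD$.
\end{prop}

\begin{proof}
Start with any boundary $\Delta_0$, and put $\Delta_{n+1}=q^{-d}\varphi_*(R+\Delta_n)$. By Lemma~\ref{lem:push}, the weight function of $\Delta_n$ is $w_n=\Lambda^nw_0$. Apply Lemma~\ref{lem:bounds} to $\Delta_0$, and then Proposition~\ref{prop:invariant}(c) to $h$. For a suitable constant $C>0$ and all $n\geq0$, we get
\[
w_n\geq\Lambda^nh\geq-Cq^{-n}(1+A)\geq-C^2q^{-n}(w_0+C).
\]
Applying $\Lambda^m$ yields
\begin{equation}\label{eq:recursion}
w_{m+n}\geq-C^2q^{-n}(w_m+C)\qquad(m,n\geq0).
\end{equation}

Fix $x\in\DD$. If some $w_m(x)$ is negative, let $m$ be the first such index. The earlier terms are nonnegative, and \eqref{eq:recursion} gives $w_{m+n}(x)\geq-C^3q^{-n}$ for all $n\geq0$. So in every case
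\[
\sum_{j=0}^{M-1}w_j(x)\geq-2C^3\qquad\text{for all }M\geq1.
\]
This bound is independent of $x$. Take $\Delta=\frac1M\sum_{j<M}\Delta_j$ with $M\geq4C^3$.
\end{proof}

\section{Proof of the Good Reduction Theorem}\label{sec:proof}

We now come to the main result, which is more precise than Theorem~\ref{thm:main} and allows singularities.

\begin{thm}\label{thm:model}
Let $(X,\varphi,L)$ be a dynamical system with $X$ geometrically integral and of klt type. Let $\xi\in\DD$ be totally invariant, with value group $\mathbb Z$. For sufficiently divisible $e$, the graded $O$-algebra
\[
S=\bigoplus_{m\geq0}\{s\in H^0(X,L^{em}):\xi(s)\geq0\}
\]
is finitely generated in degree one, and $\XX=\Proj S$ has the following properties.
\begin{enumerate}
\item[(a)] It is a normal model of $X$ of klt type. Its special fiber is integral and defines the point $\xi$.
\item[(b)] The map $\varphi$ extends to a finite endomorphism of $\XX$ with $\varphi^*\OO(1)\cong\OO(q)$.
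\item[(c)] If $X$ is smooth, then $\XX$ is smooth over $O$.
\end{enumerate}
\end{thm}

Let us first see why this implies Theorem~\ref{thm:main}. Condition (i) trivially implies (ii), so by Proposition~\ref{prop:equiv} only the implication from (v) to (i) remains. By the same proposition we may extend $K$ so that Theorem~\ref{thm:model} applies. Since $\XX$ is regular, the original polarization $L$ extends to a line bundle $\LL$ on $\XX$. The bundles $\varphi^*\LL$ and $\LL^q$ agree on $X$, and the special fiber is a principal prime divisor, so they are isomorphic. This is good reduction.

We will use three results from birational geometry. They hold over any field of characteristic zero, by base change and the Lefschetz principle, and we apply them after spreading out over an open subset of $\BB$.
\begin{enumerate}
\item[(M1)] Let $(\YY,\Theta)$ be a klt pair, projective over an affine variety, with $K_\YY+\Theta$ big on the generic fiber. Then its log canonical ring is finitely generated \cite[Thm.~1.2]{BCHM}. The $\Proj$ of this ring is the log canonical model, which is klt for the push-forward of $\Theta$.
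\item[(M2)] If $M$ is a Weil divisor on a variety of klt type, then $\bigoplus_{n\geq0}\OO(nM)$ is a finitely generated sheaf of algebras \cite[Thm.~92]{Kol}.
\item[(M3)] The punctured spectrum of the strict henselization of a klt singularity of dimension at least two has finite \'etale fundamental group \cite{Xu}.
\end{enumerate}
Statement (M3) applies at non-closed points too. Their local rings are local rings of closed points on varieties over a purely transcendental extension of $k$.

\subsection{Construction of the Model}

\begin{proof}[Proof of finite generation and of Theorem~\ref{thm:model}\emph{(a), (b)}]
For a nonzero rational section $s$ of $L$, write $\varphi^*s=us^q$ with $u\in F$. Since $\xi$ is fixed, $(q-1)\xi(s)=-\xi(u)\in\mathbb Z$. So $\xi$ takes rational values on sections of $L^N$, and integer values when $q-1$ divides $N$.

Let $\Delta$ be the boundary of Proposition~\ref{prop:boundary}, and take $\eta,r,s$ as in \eqref{eq:s}. The number $a_\eta(\xi)-\xi(s)/r$ is rational. Replacing $(r,s)$ by $(jr,t^is^j)$ for suitable $i$ and $j$, we may assume it equals $1$. Then
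\begin{equation}\label{eq:normalized}
a_\eta(x)-\frac{x(s)}{r}=w_\Delta(x)+1\qquad(x\in\DD).
\end{equation}
Let $\YY$ be adapted to $\Delta$, and let $B_h^+$ be the positive part of $B_h$. Put
\[
\Theta=B_h^++\frac12\sum_{E_i\neq E}E_i.
\]
The pair $(\YY,\Theta)$ is klt. Replacing $(r,s)$ by $(jr,s^j)$, we may assume that $r\Theta$ is integral and that $e=rc$ is divisible by $q-1$.

To a rational section $\sigma$ of $L^{em}$, with $m\geq1$, we attach the rational pluricanonical form
\[
\omega_\sigma=(\sigma/s^m)\,(\eta\wedge dt)^{\otimes rm}
\]
on $\YY$. We claim that $\sigma\in S_m$ if and only if $\omega_\sigma\in H^0(\YY,rm(K_\YY+\Theta))$.

The conditions on $\omega_\sigma$ along horizontal divisors say exactly that $\sigma$ is regular on $X$, since $B_h^+-B_h$ is effective and exceptional over the normal variety $X$. Let $x_i=\ord_{E_i}/b_i$. By \eqref{eq:normalized},
\[
\frac{\ord_{E_i}(\omega_\sigma)}{rm}=b_i\left(\frac{x_i(\sigma)}{rm}+w_\Delta(x_i)+1\right)-1.
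\]
For $E_i=E$ we have $b_i=1$ and $w_\Delta(x_i)=0$, so the condition along $E$ is $\xi(\sigma)\geq0$. If $\sigma$ is regular and this holds, then $x_i(\sigma)\geq0$ for all $i$ by Proposition~\ref{prop:invariant}(b). The right-hand side is then at least $b_i/2-1\geq-1/2$, so the conditions along the other $E_i$ hold automatically. This proves the claim.

Thus $S$ is a Veronese subring of the log canonical ring of $(\YY,\Theta)$. By (M1), it is finitely generated and $\XX$ is normal and of klt type. After multiplying $e$, we may assume that $S$ is generated in degree one. The generic fiber of $\XX$ is $X$. A homogeneous element lies in $tS$ exactly when its value under $\xi$ is positive, so $S/tS$ is a domain and its generic point defines $\xi$. This proves (a).

Finally, $\varphi^*$ maps $S_m$ into $S_{qm}$, and $S$ is integral over $\varphi^*S$ by Proposition~\ref{prop:invariant}(a). Being finitely generated, it is finite over $\varphi^*S$. This proves (b).
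\end{proof}

\subsection{Divisors on the Model}

For the rest of the section, $X$ is smooth.

\begin{lem}\label{lem:factorial}
Every Weil divisor on $\XX$ is $\QQ$-Cartier.
\end{lem}

\begin{proof}
The special fiber is a principal prime divisor, so $\Cl(\XX)=\Pic(X)$. For a Weil divisor $M$, the ideal $\fb(M)=\OO(M)\cdot\OO(-M)\subset\OO_\XX$ is trivial on $X$. Let $\ell(M)$ be the least $j\geq0$ with $t^j\in\fb(M)$. This number depends only on the class of $M$, and
\[
\ell(-M)=\ell(M),\qquad\ell(M+M')\leq\ell(M)+\ell(M'),\qquad\ell(\varphi^*M)\leq\ell(M).
\]
So $\|M\|=\lim_n\ell(nM)/n$ defines a seminorm on $\Pic(X)_\QQ$ with $\|\varphi^*M\|\leq\|M\|$.

By Serre's theorem \cite{Ser}, the eigenvalues of $\varphi^*$ on the $i$th cohomology group of $X$ have absolute value $q^{i/2}$. The characteristic polynomial on $H^2$ kills the N\'eron--Severi group up to torsion, and the one on $H^1$ kills $\Pic^0$. Hence $M$ lies in a finite-dimensional $\varphi^*$-stable subspace of $\Pic(X)_\QQ$ on which all eigenvalues have absolute value greater than $1$. In this subspace $(\varphi^*)^{-n}M\to0$. Therefore $\|M\|\leq\|(\varphi^*)^{-n}M\|\to0$, and $\|M\|=0$.

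Apply (M2) to $M$ and $-M$. For sufficiently divisible $N$, we obtain $\fb(nNM)=\fb(NM)^n$ for all $n\geq1$. Suppose $\fb(NM)$ vanishes at some point, and let $\nu$ be a real valuation of $F$ centered there. Then
\[
\ell(nNM)\,\nu(t)\geq n\,\nu(\fb(NM))>0\qquad\text{for all }n\geq1,
\]
which contradicts $\|M\|=0$. So $\fb(NM)=\OO_\XX$, which means that $\OO(NM)$ is invertible.
\end{proof}

\subsection{Smoothness of the Model}

Let $\fa\subset\OO_\XX$ be the coherent ideal of values $D(t)$, where $D$ runs over the local $k$-derivations of $\OO_\XX$. Let $Z$ be its zero locus.

\begin{lem}\label{lem:ideal}
The ideal $\fa$ has the following properties.
\begin{enumerate}
\item[(a)] $Z$ is the locus where $\XX$ is not smooth over $O$.
\item[(b)] For every $n\geq1$ and every local $\OO_\XX$-linear map $\tau:\varphi^n_*\OO_\XX\to\OO_\XX$, we have $\tau(\varphi^n_*\fa)\subset\fa$.
\item[(c)] $\varphi^{-1}(Z)=Z$.
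\end{enumerate}
\end{lem}

\begin{proof}
(a) At a smooth point the derivation $d/dt$ of $O$ lifts, so $\fa$ is trivial there. Conversely, suppose $D(t)=1$ near a point $y$ of the special fiber. The Fitting ideal $J=\operatorname{Fitt}_{d+1}(\Omega^1_{\XX/k})$ defines the singular locus of $\XX$, so it contains some $t^j$. This ideal is stable under derivations \cite{Har}. Hence $j!=D^j(t^j)\in J$, and $\XX$ is regular at $y$. Also $t\notin\mm_y^2$, because $D(\mm_y^2)\subset\mm_y$. So the special fiber is regular at $y$, and hence smooth.

(b) If $D$ is a derivation, then so is $\tau\circ D\circ(\varphi^n)^*$, and its value on $t$ is $\tau(D(t))$.

(c) Suppose $y'\notin Z$, and let $y=\varphi(y')$. The completion of $(\varphi_*\OO_\XX)_y$ is a product of local rings indexed by $\varphi^{-1}(y)$. The idempotent belonging to $y'$ lies in the ideal generated by $\fa$. Its trace is the rank of the corresponding factor, which is a positive integer and so a unit. Taking $\tau$ to be the trace in (b), we conclude that $y\notin Z$. Thus $\varphi^{-1}(Z)\subset Z$. The descending chain $\varphi^{-n}(Z)$ stabilizes and $\varphi$ is surjective, so equality holds.
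\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}\emph{(c)}]
Suppose $Z$ is nonempty, and let $W$ be an irreducible component with generic point $\zeta$. The generic fiber is smooth and the special fiber is reduced. So $W$ lies in the special fiber and $\dim W<d$.

By Lemma~\ref{lem:ideal}(c), $\varphi$ permutes the components of $Z$. Replace $\varphi$ by an iterate that fixes them all. Then $\varphi^{-1}(\zeta)=\{\zeta\}$, so $\varphi^*$ is a finite local endomorphism of rank $q^d$ of the ring $P=\OO_{\XX,\zeta}$. Its residue degree is $q^{\dim W}$, because $\varphi|_W$ is polarized by $\OO(1)$. The ideal $\fa P$ is primary to the maximal ideal $\mm$, and the punctured spectrum of $P$ is regular. Let $\pi$ be the fundamental group in (M3) for $P$; it is finite.

Let $\mathcal R$ be the ramification divisor of $\varphi$ on $\Spec P$. The ramification divisor of $\varphi^n$ is
\[
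\mathcal R_n=\sum_{j=0}^{n-1}(\varphi^j)^*\mathcal R.
\]
If $\mathcal R=0$, then purity of the branch locus shows that every $\varphi^n$ is \'etale over the punctured spectrum. After strict henselization we obtain connected \'etale covers of degree $q^{n(d-\dim W)}$ for all $n$. This contradicts the finiteness of $\pi$. Hence $\mathcal R\neq0$.

By Lemma~\ref{lem:factorial}, the classes $(\varphi^j)^*K_\XX$ all lie in the $N$-torsion subgroup of $\Cl(P)$ for a single $N$. This subgroup is finite. Indeed, it injects into the $N$-torsion of the class group of the strict henselization, which by Kummer theory is a quotient of $\operatorname{Hom}(\pi,\mathbb Z/N)$. So there are $a<b$ with $(\varphi^a)^*K_\XX=(\varphi^b)^*K_\XX$ in $\Cl(P)$. Since $\mathcal R\sim K_\XX-\varphi^*K_\XX$, the nonzero effective divisor $\sum_{j=a}^{b-1}(\varphi^j)^*\mathcal R$ is principal. Let $u\in\mm$ be an equation for it.

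For $l\geq1$, put
\[
u_l=\prod_{i=0}^{l-1}\big(\varphi^{i(b-a)}\big)^*u\in\mm^l,\qquad n=a+l(b-a).
\]
Then $\Div(u_l)\leq\mathcal R_n$, so $1/u_l$ lies in the inverse different of $\varphi^n$. Hence $\tau(f)=\Tr_{\varphi^n}(f/u_l)$ is regular in codimension one for every $f\in P$, and by normality it defines a $P$-linear map $\tau:\varphi^n_*P\to P$. Take $l$ so large that $\mm^l\subset\fa P$. Lemma~\ref{lem:ideal}(b) gives
\[
q^{dn}=\tau(u_l)\in\fa P.
\]
This is impossible, as $q^{dn}$ is a unit. So $Z$ is empty, and $\XX$ is smooth over $O$.
\end{proof}

\section{Corollaries of the Good Reduction Theorem}\label{sec:cor}

Throughout this section, the dynamical systems are defined on smooth geometrically connected varieties. Our first corollary says that such a system cannot acquire singularities in a family.

\begin{cor}
Let $\ZZ$ be a normal model of $X$ with reduced special fiber. Suppose that $\varphi$ extends to $\ZZ$ and that a power of $L$ extends to an ample line bundle $\mathcal M$ on $\ZZ$. Then $\ZZ$ is smooth over $O$.
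\end{cor}

\begin{proof}
As in the proof of Proposition~\ref{prop:equiv}, each component of the special fiber gives a point that is totally invariant for an iterate. By Proposition~\ref{prop:invariant}(d), there is only one component $E$, and $\xi=\ord_E$ has value group $\mathbb Z$. The section ring of $\mathcal M$ consists of the sections $s$ over $X$ with $\ord_E(s)\geq0$. On sections of $\mathcal M^N$, the difference $\ord_E(s)-\xi(s)$ is $N$ times a rational constant. So the section ring and $S$ have isomorphic Veronese subrings, and $\ZZ\cong\XX$.
\end{proof}

Next we combine Theorem~\ref{thm:main} with equidistribution. Comparing two limit measures in this way is the method of Ullmo and Zhang.

\begin{proof}[Proof of Theorem~\ref{thm:bogomolov}]
Suppose the set is Zariski dense for every $\varepsilon>0$. After extending $K$ and replacing $Y$ by a component, we may assume that at a place $v$ the first system has the model $\XX$ of Theorem~\ref{thm:model}, while the second has genuinely bad reduction. There is a generic net of closed points of $Y$ along which both heights tend to zero. Passing to a subnet, we may assume that their Galois orbit measures converge to a probability measure $\nu$ on $Y^{\operatorname{an}}_v$.

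Let $Y_1\subset X$ be the image of $Y$. It contains a generic small net, so $h_\varphi(Y_1)=0$ by the theorem of successive minima \cite[\S5]{Fab}. Apply Faber's theorem \cite[Thm.~4.1]{Fab} to $Y_1$ and to $X'$. It shows that $\nu$ projects to the measure $\mu_{Y_1,\varphi,v}$ of the invariant metric restricted to $Y_1$, and also to $\mu_{\varphi',v}$.

Up to a constant, the invariant metric on $L$ comes from $\OO(1)$ on $\XX$. So $\mu_{Y_1,\varphi,v}$ is supported on finitely many divisorial points of $Y_1$ \cite[\S2.4]{Fab}. As $Y\to Y_1$ is generically finite, $\nu$ is supported on finitely many divisorial points of $Y$. By Abhyankar's inequality, a divisorial valuation of $K(Y)$ restricts to a divisorial valuation of $K(X')$. Hence $\mu_{\varphi',v}$ has a divisorial atom. This contradicts Theorem~\ref{thm:main}.
\end{proof}

Our last corollary is the dynamical analogue of the fact that good reduction of abelian varieties passes to quotients and is invariant under isogeny. The map need only be rational.

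\begin{cor}
Let $\rho:X\dashrightarrow X'$ be a dominant rational map with $\rho\circ\varphi=\varphi'\circ\rho$. If $(X,\varphi,L)$ has potential good reduction at $v$, then so does $(X',\varphi',L')$. The converse holds when $\dim X=\dim X'$. In particular, potential good reduction is invariant under birational conjugacy.
\end{cor}

\begin{proof}
Preperiodic points are Zariski dense in $X$ \cite{Fak}, so there is a generic net $(x_\alpha)$ of them. On a dense open set $U$ where $\rho$ is defined, we have $h_{\varphi'}(\rho(x))\leq C(h_\varphi(x)+1)$ for some constant $C$. For fixed $n$, both $x_\alpha$ and $\varphi^n(x_\alpha)$ eventually lie in $U$. If $(\varphi')^*L'\cong(L')^{q'}$, it follows that eventually
\[
(q')^n\,h_{\varphi'}(\rho(x_\alpha))=h_{\varphi'}\big(\rho(\varphi^n(x_\alpha))\big)\leq C.
\]
Thus $h_{\varphi'}(\rho(x_\alpha))\to0$, and small points are Zariski dense in the closure of the graph of $\rho$. Apply Theorem~\ref{thm:bogomolov} to this subvariety, exchanging the two factors for the converse.
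\end{proof}

\section{Appendix}\label{sec:appendix}

In both examples $K=k(t)$ and $v$ is the place $t=0$. The first shows that the word ``divisorial'' cannot be removed from Theorem~\ref{thm:main}(iii).

\begin{example}\label{ex:zero}
Let $k$ have characteristic zero, and let $\varphi$ be the endomorphism of $\PP^2$ extending
\[
(x,y)\mapsto\left(x^2,\ \frac{y^2-x+2}{t}\right).
\]
Take a preimage under $\varphi^n$ of the Gauss point in coordinates $(x_0,y_0)$. The successive coordinates satisfy $x_j^2=x_{j-1}$ and $y_j^2=x_j-2+ty_{j-1}$. By induction they are all units, and their residues satisfy $\bar y_j^2=\bar x_j-2$ for $1\leq j\leq n$. As polynomials in $\bar x_n$, the elements $\bar x_j-2$ are squarefree and pairwise coprime. So the residue degree is at least $2^n\cdot2^n=\deg(\varphi^n)$, and the preimage is unique. By Lemma~\ref{lem:measure}, $\muinv$ is a limit of Dirac masses, and hence a Dirac mass.

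Now consider a fixed point $(1,y)$ with $y^2-ty+1=0$. The differential of $\varphi$ there has the eigenvalue $2y/t$, which is not integral at $v$. If $\varphi$ extended to a model, it would act on the finitely generated module of relative differentials along the closure of this point, and all eigenvalues would be integral. So the reduction is genuinely bad.
\end{example}

The second example shows that the hypothesis on the characteristic is needed.

\begin{example}\label{ex:p}
Let $k$ have characteristic $p$, and let $\varphi$ be the endomorphism of $\PP^2$ extending $(x,y)\mapsto(x^p,y^p+x/t)$. Adjoin a root $\gamma$ of $\gamma^p-\gamma=1/t$; note that $|\gamma|>1$. In the coordinates $X/Z=x$ and $Y/Z=y/\gamma$, the plane has the model
\[
\{Y^p+XZ^{p-1}=\gamma^{-p}U\}\subset\PP(1,1,1,p).
\]
The map $\varphi$ extends to this model as
\[
(X:Y:Z:U)\mapsto(X^p:\gamma^{-1}U-XZ^{p-1}:Z^p:U^p).
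\]
The special fiber is integral, so $\muinv$ is the Dirac mass at a divisorial point. It is also singular, at the vertex $(0:0:0:1)$.

A polarized model with integral special fiber to which $\varphi$ extends is unique, since it is the $\Proj$ of the ring of sections of supremum norm at most $1$ for the invariant metric. A smooth model of $\PP^2$ has Picard group $\mathbb Z$, so it is polarized by the extension of $\OO(1)$. Hence $\varphi$ extends to no smooth model over any finite extension of $K$.
\end{example}

\end{document}
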